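\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\QI}{\mathrm{QI}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Standing assumption}
\numberwithin{equation}{section}

\begin{document}

\title{Quasi-isometric rigidity of fillings of hyperbolic manifolds}
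\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the hyperbolic groups obtained from a cusped hyperbolic manifold of odd dimension at least $5$ by long, full rank Dehn fillings of bounded shape have finite index in their quasi-isometry groups (see Theorem \ref{t:main}). We also answer a question of Fujiwara and Manning on the number of quasi-isometry types of fillings, for suitable manifolds in these dimensions, whenever some cusp is collapsed to a point.

The proofs recover a locally finite graph on the singular points of the filling from a Lagrangian subspace defined by $\ell^2$--cohomology (see Section \ref{s:rigid}).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Dehn filling produces many groups from one cusped hyperbolic manifold. This paper is about how much of such a group can be recovered from its large scale geometry.

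We recall the terms. A \emph{quasi-isometry} is a map with coarsely dense image which distorts distances by at most a multiplicative and an additive constant. The self-quasi-isometries of a finitely generated group $G$, taken up to bounded distance, form a group $\QI(G)$. Left translation gives a homomorphism $G\to\QI(G)$, and a very strong form of rigidity holds when this map is injective with image of finite index.

Schwartz \cite{Sch} proved that if $M$ is a cusped hyperbolic manifold of dimension at least $3$, then $\QI(\pi_1M)$ is the commensurator of $\pi_1M$. In dimension $3$, filling destroys this rigidity. Long fillings are closed hyperbolic manifolds, so their groups are all quasi-isometric and have enormous quasi-isometry groups.

In higher dimensions, Mosher and Sageev \cite{MS} collapsed large toral cusps to points and obtained negatively curved pseudomanifolds. Fujiwara and Manning \cite{FM} collapsed subtori of any dimension. They showed that if these tori have no closed geodesic of length at most $2\pi$, then the resulting \emph{$2\pi$--filling} is nonpositively curved, and the shape of its boundary at infinity depends only on the dimensions of the tori. When all cusps are collapsed to points, the boundaries are even homeomorphic, by work of \'Swi\k{a}tkowski \cite{Sw}. This leaves the following problem.

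\begin{question}[{\cite[Question 6.3]{FM}}]\label{q:FM}
Fix a hyperbolic $(n+1)$--manifold with toral cusps and a set $A\subseteq\{1,\dots,n\}$. Let $\cM_A$ consist of the fundamental groups of those $2\pi$--fillings in which the dimensions of the collapsed tori form the set $A$. Into how many quasi-isometry classes does $\cM_A$ fall?
\end{question}

We show that in odd dimensions at least $5$, fillings with isolated singular points behave in the opposite way to fillings of $3$--manifolds. Schwartz differentiates boundary maps, which is not possible on the fractal boundaries that occur here. We use cohomology instead. Cup products at infinity show that a quasi-isometry permutes the singular points. Each singular point carries the middle cohomology of a torus, and the square summable combinations of these classes which vanish in $\ell^2$--cohomology form a Lagrangian subspace. For the right inner products, the matrix entries of the orthogonal projection to this subspace give quasi-isometry invariants of \emph{pairs} of singular points. The pairs with large entries form a connected, locally finite graph on which every quasi-isometry acts.

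\subsection{Outline}
Section \ref{s:results} states the results, and Section \ref{s:prelim} describes the filled space. Section \ref{s:lag} introduces the Lagrangian. In Section \ref{s:cocycles} we construct elements of it by transporting differential forms along geodesics. Section \ref{s:rigid} proves the main theorem, and Section \ref{s:partial} treats partial cones. Section \ref{s:questions} lists some questions.

\section{Statements of results}\label{s:results}

\subsection{Fillings}
\begin{assumption}\label{standing}
The integer $n=2j$ is even and at least $4$. The manifold $M$ is an oriented, noncompact hyperbolic $(n+1)$--manifold of finite volume, all of whose cusps are toral.
\end{assumption}

Every nonuniform lattice in $\mathrm{Isom}(\Hy^{n+1})$ has a finite index subgroup which is the fundamental group of such an $M$. Put $\Gamma=\pi_1M$ and fix disjoint horospherical cusp neighborhoods. Their boundaries identify the cusp groups $P_1,\dots,P_m$ with lattices in $\R^n$.

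\begin{definition}
An \emph{$(L,b)$--filling} is a quotient $G=\Gamma/K$, where $K$ is the normal closure of finite index subgroups $N_i\le P_i$ such that each torus $\R^n/N_i$ has systole at least $L$ and diameter at most $bL$.
\end{definition}

The basic example is $N_i=pP_i$. Here $b$ depends only on $M$, and $L$ is proportional to the integer $p$.

\begin{remark}\label{r:congruence}
For all large primes $p$ there is a normal subgroup $\Gamma_p$ of finite index with $\Gamma_p\cap P_i=pP_i$ for every $i$. Indeed, by local rigidity $\Gamma$ is linear over a ring of $S$--integers, and we take the kernel of reduction mod $p$. For all but finitely many $p$, an element of the unipotent group $P_i$ is trivial mod $p$ exactly when its logarithm vanishes mod $p$, that is, when it lies in $pP_i$.

Let $M_p$ be the corresponding cover. The Mosher--Sageev group $G_p$, obtained by collapsing the cusps of $M_p$ to points, has finite index in the filling with $N_i=pP_i$.
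\end{remark}

\subsection{Main results}
\begin{theorem}\label{t:main}
Assume \ref{standing}. For every $b$ there is an $L_0$ such that, if $G$ is an $(L,b)$--filling with $L\ge L_0$, then $G\to\QI(G)$ is injective and its image has finite index.
\end{theorem}

\begin{corollary}\label{c:main}
Let $G$ be as in Theorem \ref{t:main}.
\begin{enumerate}
\item Every finitely generated group quasi-isometric to $G$ has a quotient by a finite normal subgroup which is commensurable with $G$.
\item Only finitely many $(L,b)$--fillings with $L\geq L_0$ are quasi-isometric to $G$.
\end{enumerate}
In particular the torsion-free hyperbolic groups $G_p$, whose boundaries are all homeomorphic, fall into infinitely many quasi-isometry classes.
\end{corollary}
\begin{proof}
The group $\QI(G)$ is hyperbolic. A group quasi-isometric to $G$ quasi-acts on $G$, and by the standard argument \cite{DK} it maps to $\QI(G)$ with finite kernel and with image of finite index. This gives (1). A filling as in (2) embeds in $\QI(G)$ and contains the finite groups $P_i/N_i$. Finite subgroups of a hyperbolic group have bounded order, so there are finitely many possible $N_i$. The statement about boundaries is \cite[Theorem 3]{Sw}.
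\end{proof}

For a fixed manifold, $\cM_{\{n\}}$ has at most one element, and Corollary \ref{c:main} is the natural substitute for Question \ref{q:FM} in that case. For larger sets $A$ we answer the question as it was asked.

\begin{theorem}\label{t:mixed}
Assume \ref{standing}. There is a finite cover of $M$ for which $\cM_A$ contains infinitely many quasi-isometry classes for every $A$ with $\{n\}\subsetneq A\subseteq\{1,\dots,n\}$.
\end{theorem}

Our method says nothing when $\dim M$ is even, or when no cusp is collapsed to a point.

\begin{remark}
Groups with a common tree of manifolds as boundary have been distinguished by showing that their conformal dimensions tend to infinity \cite{CDSS,Ma}. For our groups the conformal dimension stays below $n+1$ (Lemma \ref{l:dim}). The following ingredients adapt known ideas.
\begin{itemize}
\item The Lagrangian of Section \ref{s:lag} is an $\ell^2$ version of ``half lives, half dies''. Our construction of its elements is modelled loosely on Eisenstein cohomology \cite{Ha}.
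\item Lemma \ref{l:torus} is a form of the Lorentz local field computation in electrostatics. Lemma \ref{l:equi} rests on Margulis' use of mixing to equidistribute horospheres.
\item Lemma \ref{l:balance} is a normalization of Kempf--Ness type \cite{KN}.
\item The invariant metric in Proposition \ref{p:discrete} comes from work on the Hilbert--Smith conjecture by Repov\v{s}--\v{S}\v{c}epin, Martin and Mj \cite{RS,Mar,Mj}. Our boundaries are not homology manifolds, so we finish with a degree argument in place of Yang's theorem.
\end{itemize}
\end{remark}

\section{Preliminaries}\label{s:prelim}

We fix $M$ and $b$, and always take $L$ large. Constants $C$ may depend on $M$, on $b$ and on auxiliary parameters fixed before $L$, but not on the filling. The symbol $o(1)$ refers to $L\to\infty$.

\subsection{The filled space}
By the Dehn filling theorem \cite{GM1,Os}, $K\cap P_i=N_i$. So the hyperbolic manifold $\Hy^{n+1}/K$ has cusps $B_w$, indexed by a set $V$, with cross sections $\R^n/N_i$. Let $Y$ be the complement of their interiors. Then $G$ acts freely on $Y$, and $Y/G$ is the compact core of $M$.

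Let $f(t)=\frac12(e^t-\theta(t-t_0)e^{-t})$, where $\theta$ is a fixed smooth function which decreases from $1$ to $0$ on $[0,1]$ and is constant on either side. Let $T$ be a flat torus of systole at least $7$, and consider the cone $dt^2+f(t)^2g_T$. It is CAT$(-1)$ near its vertex \cite{AB}, \cite[Section 4]{FM}, and it is a hyperbolic cusp for $t\ge t_0+1$. Its sectional curvatures lie between $-f''/f$ and $-(f'/f)^2$. Fix $t_0$ so large that they are at most $-\kappa^2$, where $\kappa=2n/(2n+1)$. Put
\[ s_0=\tfrac72e^{t_0+1},\qquad \eta=s_0/L,\qquad \ell=\log(1/\eta).\]
Choose upper half-space coordinates, equivariantly up to translation, in which
\[ B_w=\{(x,y)\mid x\in T_w,\ y\ge\eta\},\qquad T_w=\R^n/\eta N_i .\]
The tori $T_w$ have systole at least $s_0$ and range over a compact family independent of $L$. Replace $D_w=\{y\ge1\}$ by the cone $\{t\le t_0+1\}$, and call its vertex $w$. We keep the names $B_w$ and $D_w$ for the modified sets, which are balls about $w$.

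The resulting space $X$ is simply connected, since $K$ is generated by cusp groups. Hence it is CAT$(-\kappa^2)$, and $G$ acts on it properly and cocompactly. The \emph{depth} of a point is its distance from $Y$. Let $Y_R$ be the set of points of depth at most $R$.

\begin{lemma}\label{l:dim}
The boundary $\partial X$ has an Ahlfors $Q$--regular visual metric with $Q<n+1$.
\end{lemma}
\begin{proof}
The sets $D_w$ are convex and at least $2\ell$ apart. A geodesic of length $d$ between points of $Y$ therefore meets at most $1+d/2\ell$ of them. Each passage through $D_w$ can be replaced by a path of bounded length on $\partial D_w$. So the endpoints are at distance at most $(1+C/\ell)d+C$ in $\Hy^{n+1}/K$, and the growth exponent $h$ of $G$ on $X$ is at most $n(1+C/\ell)$. Bourdon's metric \cite{Bo} is Ahlfors regular of dimension $h/\kappa$ by \cite{Co}, and $n/\kappa=n+\frac12$.
\end{proof}

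\subsection{$\ell^2$--cohomology}\label{ss:l2}
Triangulate $X$ equivariantly, and write $\bar H^*_{(2)}$ for reduced $\ell^2$--cohomology. A quasi-isometry between two such spaces induces a chain homotopy equivalence with bounded integer coefficients, which stays at bounded distance from the given map. It therefore induces compatible isomorphisms on $H_c^*$ and $\bar H^*_{(2)}$; see \cite{Pa}. For $q\ge1$ there is a natural isomorphism $\check H^q(\partial X)\cong H_c^{q+1}(X)$ \cite{BM}.

We use three further facts about cocompact actions \cite[Chapter 1]{Lu}. The long sequence of a pair in $\bar H^*_{(2)}$ is weakly exact, meaning that each kernel is the closure of the preceding image. Poincar\'e--Lefschetz duality holds for $(Y,\partial Y)$. A closed $L^2$ form on $Y$ defines an $\ell^2$ class with the same periods.

\subsection{Rotation averages}
A symmetric operator on $\bigwedge^j\R^n$ has \emph{mean zero} if the average of its conjugates under $SO(n)$ vanishes. The commutant of $SO(n)$ is spanned by $1$ and the Hodge star $*$. Hence every symmetric operator which anticommutes with $*$ has mean zero.

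\section{Singular points and a Lagrangian}\label{s:lag}

Taking the direction at $v\in V$ defines a continuous map $\pi_v\colon(X\cup\partial X)\setminus\{v\}\to T_v$. Let $\alpha_v=\pi_v^*\colon H^*(T_v)\to\check H^*(\partial X)$, with integer coefficients.

\begin{lemma}\label{l:ring}\
\begin{enumerate}
\item For $1\le q\le n-1$, the maps $\alpha_v$ identify $\check H^q(\partial X)$ with $\bigoplus_vH^q(T_v)$. Each $\alpha_v$ is an isomorphism onto $\check H^n(\partial X)\cong\Z$ in degree $n$.
\item If $v\ne w$, then $\alpha_v(a)\alpha_w(a')=0$ for $a,a'$ of positive degree.
\item For $1\le q\le n-1$, the class $\alpha_v(a)\in H_c^{q+1}(X)$ can be supported in $D_v$. A class supported in an open ball has zero component at each $w$ outside that ball.
\end{enumerate}
\end{lemma}
\begin{proof}
For $q\ge1$, Poincar\'e duality gives
\[H_c^{q+1}(X)\cong H_c^{q+1}(X\setminus V)\cong H_{n-q}(X\setminus V).\]
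Since $X$ is contractible, Mayer--Vietoris identifies the last group with $\bigoplus_vH_{n-q}(T_v)$ if $q<n$. The class $\alpha_v(a)$ comes from $H^{q+1}(X,X\setminus\{v\})$ and corresponds to the cycle in $T_v$ dual to $a$. This proves (1) and the first part of (3). The component at $w$ is obtained by applying $\pi_w$ to the dual cycle, and $\pi_w$ is null-homotopic on a ball missing $w$. This finishes (3).

In positive degrees the cohomology of $X\setminus\{v,w\}$ embeds in $H^*(T_v)\oplus H^*(T_w)$. The class $\pi_v^*a$ vanishes on $T_w$, and $\pi_w^*a'$ vanishes on $T_v$. This proves (2).
\end{proof}

Let $\cH_v=H^j(T_v;\R)$, viewed as the space of constant $j$--forms with the $L^2$ inner product. Let $\cH$ be the Hilbert sum of the $\cH_v$, and put
\[\omega(a,a')=\sum_v\int_{T_v}a_v\wedge a'_v .\]
By Lemma \ref{l:ring}(3), the map $a\mapsto\sum_v\alpha_v(a_v)$ is a bounded operator $\cH\to\bar H_{(2)}^{j+1}(X)$. \emph{We denote its kernel by $\cL$.}

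\begin{lemma}\label{l:lag}
If $\beta$ is a closed $L^2$ $j$--form on $Y$, then its vector of classes $([\beta|_{\partial B_v}])_v$ lies in $\cL$. Moreover $\cL$ is its own annihilator under $\omega$, that is, $\cL^\perp=*\cL$.
\end{lemma}
\begin{proof}
Consider the weakly exact sequence
\[\bar H^j_{(2)}(Y)\longrightarrow\bar H^j_{(2)}(\partial Y)=\cH\longrightarrow\bar H^{j+1}_{(2)}(Y,\partial Y).\]
By excision and the contractibility of the $B_v$, the last group is $\bar H^{j+1}_{(2)}(X)$, and the kernel of the second map is $\cL$. So $\cL$ is the closure of the image of the first map. Duality identifies the second map with the $\omega$--adjoint of the first. Thus $\cL$ is also the annihilator of that image.
\end{proof}

\begin{proposition}\label{p:qi}
Let $X'$ be the space of a second filling, and let $\Phi\colon X\to X'$ be a quasi-isometry. There are a bijection $\sigma\colon V\to V'$ at bounded distance from $\Phi$ and a bounded invertible operator $\mathsf A\colon\cH'\to\cH$ such that
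\[\mathsf A\cH'_{\sigma v}=\cH_v,\qquad \mathsf A\cL'=\cL .\]
Up to the actions of $G$ and $G'$, the operator $\mathsf A$ has only finitely many different blocks.
\end{proposition}
\begin{proof}
Let $a\in\check H^1(\partial X)$ have exactly $q$ nonzero components. By Lemma \ref{l:ring}, multiplication by $a$ from $\check H^1$ to $\check H^2$ has rank $(n-1)q$. Thus the ring structure determines the union of the subgroups $\alpha_vH^1(T_v)$, and hence the subgroups themselves. So $\Phi^*$ carries the subgroup at some point $\sigma v$ onto the subgroup at $v$. Taking $j$--fold products gives the blocks of $\mathsf A$.

The cochain map induced by $\Phi$ has bounded displacement, so Lemma \ref{l:ring}(3) shows that $\sigma$ is at bounded distance from $\Phi$. It has bounded coefficients, so the blocks are bounded integer matrices, and there are finitely many of them. The same applies to a quasi-inverse. Finally, $\mathsf A$ is compatible with the isomorphism on $\bar H^{j+1}_{(2)}$. This holds on finitely supported vectors, and hence everywhere by continuity.
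\end{proof}

\section{The construction of cocycles}\label{s:cocycles}

Let $\fp$ be the space of $G$--invariant families $S=(S_v)$ of symmetric operators on the $\cH_v$ which anticommute with $*$. Its dimension depends only on $M$. Fix $d_0$ such that the horoballs in $\Hy^{n+1}$ form a connected graph when those at distance at most $d_0$ are joined. Call distinct $v,w\in V$ \emph{adjacent} if $d(B_v,B_w)\le d_0$. This section proves two statements.

\begin{proposition}\label{p:tail}
Let $\delta>0$ and let $L$ be large. For every $v$ and every $a\in\cH_v$ there is a vector $\hat a\in\cH$ with $\hat a_v=0$ and $a+\hat a\in\cL$, such that
\[\|\hat a\|^2\le(1+\delta)\|a\|^2,\qquad |\langle S\hat a,\hat a\rangle|\le\delta\|S\|\,\|a\|^2\quad\text{for all }S\in\fp .\]
\end{proposition}

\begin{proposition}\label{p:cross}
Let $L$ be large and let $v,w$ be adjacent. There are $a^1,a^2\in\cL$ whose supports are disjoint outside $\{v,w\}$, with $\int_{T_v}a^1_v\wedge a^2_v\ne0$.
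\end{proposition}

The idea is to carry a closed form on $T_v$ outward along geodesics. The $L^2$ norm of a $j$--form in dimension $2j$ is conformally invariant, so this process preserves energy, and the resulting form just fails to be square integrable. However, each time a sphere about $v$ passes a singular point it gains a torus summand. Giving the form suitable periods on that torus removes a little energy on average.

\subsection{Attaching a torus}
Let $J(x)=x/|x|^2$ be the inversion. For $x$ in a torus, $|x|$ denotes the distance to $0$. Put $\lambda=\vol(S^{n-1})/j$.

\begin{lemma}\label{l:torus}
Let $T$ be one of the tori $T_w$, and let $0<\delta<1$. There are a radius $\rho<1/10$, an operator $Z$ of mean zero, and a linear map $\Psi$ from $\bigwedge^j\R^n$ to smooth closed forms on $T\setminus\{0\}$, with the following properties.
\begin{enumerate}
\item $\Psi(e)=J^*e$ for $|x|\le2\rho$.
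\item $\Psi(e)$ is cohomologous to the constant form $c(e)=\lambda e/(2\vol T)$.
\item We have
\[\int_{T\cap\{|x|\ge\rho\}}|\Psi(e)|^2-\int_{\R^n\cap\{|x|\ge\rho\}}|J^*e|^2\le-(1-\delta)\|c(e)\|^2+\langle Ze,e\rangle .\]
\end{enumerate}
The radius $\rho$, and bounds on $Z$ and on all derivatives of $\Psi$ away from $0$, can be chosen uniformly in $T$.
\end{lemma}
\begin{proof}
Write $e'=\lambda e$ and $c=c(e)$. Let $\mathsf P$ and $\mathsf P_T$ be the orthogonal projections to exact forms on $\R^n$ and on $T$. Their kernels are $-\sum\partial_k\partial_lg\;dx_k\wedge\iota_l$, where $g$ is the respective Green function. Let $\phi$ be a radial bump function of integral one supported in $\{|x|<\rho/2\}$. Outside its support, with $\hat x=x/|x|$,
\[\mathsf P(\phi e')=\frac{je'-n\,\hat x\wedge\iota_{\hat x}e'}{\vol(S^{n-1})|x|^n}=\frac{e-2\,\hat x\wedge\iota_{\hat x}e}{|x|^n}=J^*e .\]
Near $0$ the two Green functions differ by a smooth function with Laplacian $1/\vol T$. Hence $\mathsf P_T(\phi e')=\mathsf P(\phi e')+h$ there, where $h$ has harmonic coefficients and does not depend on $\phi$. Splitting the Hessian of the difference into its trace and traceless parts gives
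\[h(0)=-\frac{e'}{2\vol T}+Z'e',\]
where $Z'$ has mean zero.

Cut off a primitive of $h+c$ which vanishes at $0$. This gives an exact form $\gamma$ which equals $h+c$ on $\{|x|\le2\rho\}$ and has $\|\gamma\|^2=O(\rho^n)|e|^2$. Set $\psi=\mathsf P_T(\phi e')+c-\gamma$. It agrees with $\mathsf P(\phi e')$ on $\{|x|\le2\rho\}$. Let $\Psi(e)$ be $\psi$ for $|x|\ge\rho$ and $J^*e$ for $|x|\leq\rho$. Then (1) and (2) hold.

The left side of (3) is $\|\psi\|^2-\|\mathsf P(\phi e')\|^2$. By the mean value property,
\[\|\mathsf P_T(\phi e')\|^2-\|\mathsf P(\phi e')\|^2=\langle e',h(0)\rangle,\qquad \langle\mathsf P_T(\phi e'),\gamma\rangle=\langle e',h(0)+c\rangle .\]
Since $c$ is orthogonal to exact forms, the left side of (3) equals
\[-\langle e',h(0)\rangle-2\langle e',c\rangle+\|c\|^2+\|\gamma\|^2=-\|c\|^2-\langle Z'e',e'\rangle+\|\gamma\|^2 .\]
Take $Z=-\lambda^2Z'$ and $\rho$ small.
\end{proof}

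From now on $\delta$ and $\rho$ are fixed, and we write $\Psi_w$ and $Z_w$ for the data of $T_w$.

\subsection{Geodesics leaving a singular point}
Fix $v\in V$, put $r=d(v,\cdot)$, and call the geodesics issuing from $v$ \emph{rays}. At a point $z$ of the hyperbolic part of $X$, let $\nu=\nabla r$. Develop a neighborhood of $z$ into $\Hy^{n+1}$. The forward endpoint of the hyperbolic geodesic tangent to $\nu$ is the \emph{endpoint} of $z$. The \emph{chart at $z$} is the upper half-space model in which $z=(0,1)$ and $\nu$ points straight down. It is unique up to an orthogonal map.

Suppose $z$ is at distance more than $t$ from every $D_w$. Near $z$, the function $r$ is a constant plus the distance to a convex subset of $\Hy^{n+1}$ at distance $t$, namely a piece of a ball about $v$. So $r$ is $C^{1,1}$, and its Hessian on $\nu^\perp$ lies between $\tanh t$ and $\coth t$. This has the following consequence.

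\begin{itemize}
\item[$(\ast)$] Take a ball of fixed radius about a point $z$ of depth at most $\ell/2$, and use the chart at $z$. Then $r-r(z)$ is $o(1)$--close to $-\log y$ in $C^1$. The endpoint map is $o(1)$--close to vertical projection in Lipschitz norm. The changes of chart to other points of the ball are $o(1)$--close to similarities on bounded sets.
\end{itemize}

For $w\ne v$, let $q_w$ be the point where $[v,w]$ enters $B_w$, and put $t_w=r(q_w)$. Translate coordinates so that $q_w=(0,\eta)$. A ray has an endpoint $x_\inn\in\R^n\cup\{\infty\}$ where it enters $B_w$, computed in coordinates lifted near $q_w$. It has an endpoint $x_\out\in T_w$ where it leaves. Call the ray \emph{deep at $w$} if $|x_\inn|\ge\rho$.

\begin{lemma}\label{l:rays}\
\begin{enumerate}
\item Rays enter $B_w$ within bounded distance of $q_w$. Those which reach depth $\ell/2$ enter within $o(1)$ of $q_w$. Deep rays reach depth $\ell-C$.
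\item If $|x_\inn|\le1/4$ or $|x_\out|\le1/4$, the ray crosses $B_w$ along a hyperbolic arc, and $x_\inn=x_\out$.
\item The entry points of deep rays are parametrized by $x_\inn\in\{|x|\ge\rho\}\cup\{\infty\}$. Their exit points are parametrized by $x_\out\in T_w\cap\{|x|\ge\rho\}$. On these exit points $x_\out-x$ is $o(1)$ in Lipschitz norm and $o(\eta)$ in size.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $z=(x,\eta)$ with $|x|\ge10\eta$. The geodesic $[q_w,z]$ lies in $B_w$. At both ends it makes an angle with the vertical of at most $2\eta/\min(|x|,1)$. The convex function $r$ has slope at $z$ at least its slope at $q_w$, where $\nu$ points straight up. So the angle between $\nu(z)$ and the downward vertical is at most twice that bound. Thus rays enter only where $|x|<10\eta$. Now $(\ast)$ at $q_w$ gives (1) and the first part of (3). It also shows that the backward endpoints of entering rays are within $O(\eta)$ of $0$.

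If $|x|\ge\rho/2$, then $\nu(z)$ is within $O(\eta)$ of vertical. So $x_\out-x=O(\eta^2)$, and by $(\ast)$ this difference has Lipschitz constant $o(1)$. In both cases of (2), the hyperbolic arc from the entry point to the exit point stays below height $1$. It is therefore a geodesic of $X$, and coincides with the ray. This proves (2), and the rest of (3) follows.
\end{proof}

\subsection{Fields}
Let $\|\cdot\|_*$ be the Sobolev norm which controls $n+1$ derivatives in $L^2$. A \emph{field} is a $j$--form which is locally the pullback, under the endpoint map, of a closed form $\varphi$ on $S^n$ in this Sobolev class. Fields are weakly closed.

For $0\le i\le n+1$, let $F_i(z)=|\nabla^i\varphi(0)|$, computed in the chart at $z$. Let $\mu$ be the transverse measure on rays which at $z$ is the pullback of Lebesgue measure in that chart. On $Y_R$, volume is comparable to $d\mu\,dr$. Moving a distance $t$ along a hyperbolic ray multiplies $F_i$ by $e^{-(j+i)t}$ and $\mu$ by $e^{nt}$. Thus the \emph{energy} $F_0^2\,d\mu$ is preserved, and $F_i^2\,d\mu$ is multiplied by $e^{-2it}$. Put $F_+^2=\sum_{i\ge1}F_i^2$ and $F^2=F_0^2+F_+^2$.

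We now build a field $\beta$ on the points of depth less than $\ell/2$. Its \emph{source} is a smooth closed $j$--form $\psi$ on $T_v$. Rays are vertical in $B_v$, so $\psi$ defines a field there. We transport it along rays, and change it only where a ray is deep at some $w$.

To describe the change, use the coordinate $\zeta=J(x_\inn)$. The rays entering deep at $w$ carry a closed form $\varphi_\inn$ on the ball $\Omega=\{|\zeta|\le1/\rho\}$. Put $e_w=\varphi_\inn(0)$. Fix a $\|\cdot\|_*$--bounded linear operator $\mathsf p$ which assigns primitives to closed forms on $\Omega$. Fix also a smooth function $\vartheta$ equal to $1$ near $\partial\Omega$ and to $0$ for $|\zeta|\le1/(2\rho)$. The deep rays leave $B_w$ carrying the form
\begin{equation}\label{e:rule}
\varphi_\out=\Psi_w(e_w)+J^*d\big(\vartheta\,\mathsf p(\varphi_\inn-e_w)\big)\qquad\text{on }T_w\cap\{|x|\ge\rho\},
\end{equation}
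where the second term is extended by zero for $|x|\ge2\rho$. This agrees with $J^*\varphi_\inn$ near $|x|=\rho$. By Lemma \ref{l:rays}, the result is again a field.

Deep rays spend time at least $2\ell-C$ in $B_w$. So the field near $q_w$ depends only on points $u$ with $t_u<t_w-\ell$, and $\beta$ is defined by induction on $t_w$. Away from a disk, $\beta|_{\partial B_w}$ is the pullback of $\Psi_w(e_w)$ under $x_\out$. Its class is therefore $c_w:=c(e_w)\in\cH_w$.

We also allow a second source at one point $w_0\neq v$. This is a smooth closed form $\psi'$ on $T_{w_0}$, vanishing near $\{|x|\le\rho\}$, which is added to \eqref{e:rule}. It changes the class at $w_0$ by $[\psi']$. Put $\cE=\|\psi\|_*^2+\|\psi'\|_*^2$. No constant below depends on the sources.

\subsection{Energy estimates}
Let
\[m_w^2=\eta^n\int_{\{d(\cdot,q_w)\le2\}}F^2 .\]
The chart at $q_w$ has coordinate $\eta\zeta$. On its unit ball the incoming form has norm $\|\cdot\|_*\le C\eta^{-j}m_w$, by $(\ast)$. Sobolev embedding bounds the derivatives of order at most $j$ pointwise. Rescaling to $\Omega$, and using the $L^2$ bounds for the higher derivatives, gives
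\begin{equation}\label{e:small}
|e_w|\le Cm_w,\qquad\|\varphi_\inn-e_w\|_*\le C\eta\,m_w .
\end{equation}
In particular the form \eqref{e:rule} has $\|\varphi_\out\|_*\le Cm_w$. Let $\inn_w$ and $\out_w$ be the energies entering and leaving $B_w$ on deep rays. Lemma \ref{l:torus} and \eqref{e:small} give
\begin{equation}\label{e:gain}
\out_w-\inn_w\le-(1-\delta)\|c_w\|^2+\langle Z_we_w,e_w\rangle+C\eta\,m_w^2 .
\end{equation}
If $\psi'\ne0$, a term $C\cE/\eta$ must be added on the right for $w=w_0$.

Trace each ray back to the last place where its form was changed. Over the exit points of deep rays at $w$ we have $\int F^2d\mu\le C\|\varphi_\out\|_*^2$, and over $\partial B_v$ we have $\int F^2d\mu\le C\cE$. The scaling laws give, for each fixed $R$,
\[\int_{Y_R\cap\{t\le r\le t+1\}}F^2\le C\Big(\cE+\sum_{t_u<t-\ell}m_u^2\Big).\]
The balls defining the $m_w$ have bounded overlap. So the sum of $m_w^2$ over $t\le t_w\le t+1$ is at most $C\eta^n(\cE+\sum_{t_u<t}m_u^2)$, and these sums grow with exponent at most $C\eta^n$.

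Fix $\tau>0$ and use the weight $\chi(t)=\exp(-\eta\max(t-\tau,0))$, writing $\chi_w=\chi(t_w)$. Since $C\eta^n<\eta$, all the weighted sums and integrals below converge. Put
\[I=\eta^n\int_{Y_2}\chi(r)F^2,\qquad\text{so that}\qquad\sum_w\chi_wm_w^2\le CI .\]
The quantity $F_+^2d\mu$ decays exponentially along rays, and $\chi$ is nonincreasing. The same tracing argument therefore gives
\begin{equation}\label{e:smooth}
\int_{Y_R}\chi(r)F_+^2\le C(\cE+I).
\end{equation}
Finally, the energy entering on deep rays at $w$ comes from $\psi$ or from deep exits at points $u$ with $t_u<t_w$, and none of it is used twice. Hence
\begin{equation}\label{e:budget}
\sum_w\chi_w(\inn_w-\out_w)\le\|\psi\|^2 .
\end{equation}

\subsection{Equidistribution}
The term $\langle Z_we_w,e_w\rangle$ in \eqref{e:gain} can outweigh the gain at any one torus. We show that it averages out.

\begin{lemma}\label{l:equi}
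Uniformly in the sources and in $\tau$, we have
\[I\le C\Big(\cE+\sum_w\chi_w|e_w|^2\Big),\qquad\Big|\sum_w\chi_w\langle Q_we_w,e_w\rangle\Big|\le o(1)(I+\cE)\]
for every $G$--invariant family of mean zero operators $Q_w$ of norm at most one.
\end{lemma}
\begin{proof}
Both claims are clear if $I\le\eta\cE$. So consider a sequence of examples with $L\to\infty$ and $\cE<I/\eta$. It suffices to find a subsequence along which $I^{-1}\sum\chi_w|e_w|^2$ has a positive limit and $I^{-1}\sum\chi_w\langle Q_we_w,e_w\rangle$ tends to zero. A $G$--invariant family is a choice of one operator for each cusp of $M$, so we may assume that the $Q_w$ converge.

Put $I'=\eta^{-n}I$. For each fixed $R$,
\begin{equation}\label{e:mass}
\int_{Y_R}\chi F_+^2=o(I'),\qquad\int_{Y_R}\chi F_0^2\le CI' .
\end{equation}
The first estimate is \eqref{e:smooth}. For the second, integrate the inequality $|\nabla F_0|\le C(F_0+F_1)$ along vertical segments in the cusps, starting in $Y_2$.

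Consider oriented orthonormal frames $g$ with first vector $\nu$. Such a frame determines a chart, and we let $\varphi_g\in\bigwedge^j\R^n$ be the value $\varphi(0)$ in that chart. Let $dg$ be volume times Haar probability measure on the fiber $SO(n)$. Push the tensor valued measure
\[\chi\,\varphi_g\otimes\varphi_g\,dg/I'\]
forward to the frame bundle $\Gamma\backslash SO_0(n+1,1)$ of $M$. By \eqref{e:mass}, a subsequence converges to a positive semidefinite Radon measure $\mathsf m$. It is nonzero, because the mass over $Y_2$ tends to one.

We compare these measures with the \emph{model} in which $r=-\log y$ and both $\varphi$ and $\chi$ are constant. On a ball of fixed radius about a point of $Y_R$, use the chart at the center. By $(\ast)$ and Sobolev embedding, $\varphi$ differs from a constant by at most
\[C\Big(\int F_+^2\Big)^{1/2}+o(1)\Big(\int F_0^2\Big)^{1/2},\]
where the integrals are over a larger ball. The remaining data are $o(1)$--close to those of the model. By \eqref{e:mass} and Cauchy--Schwarz, replacing the measure by its model on each of a family of such balls with bounded overlap changes the integral of a fixed test function by $o(1)$ in total.

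The model measure has the form $\varphi\otimes\varphi\,dx\,dy/y$. It is invariant under the geodesic flow and under parallel translation of frames along the expanding horospheres $y=\mathrm{const}$. Apply the comparison to the lifts of a small ball in $M$. It follows that $\mathsf m$ has both of these invariances.

Any positive Radon measure with these invariances is a multiple of Haar measure. To see this, average a test function over a horospherical disk pushed forward by the flow. This does not change its integral. As the time tends to infinity, the averages converge at every point to the Haar mean, by mixing \cite{KM}. Fatou's lemma shows that the measure is finite, and dominated convergence then identifies it. Applying this to the scalar components of $\mathsf m$, we find that $\mathsf m$ is Haar measure times a constant tensor $\Theta$. This tensor is nonzero, positive semidefinite and $SO(n)$--invariant.

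It remains to choose a test function. Take a unit vector near $\partial B_w$ which points nearly straight up. Invert at its backward endpoint and rescale by $\eta$. The vector becomes a downward vector at a point $(\zeta',y')$ near $(0,1)$. To a frame with this first vector, assign $\phi(\zeta',y')$ times the operator $Q_w$, acting on forms written in the coordinates $\zeta'$. Here $\phi\ge0$ is a fixed bump function with small support about $(0,1)$. This defines a compactly supported function on the frame bundle of $M$.

By Lemma \ref{l:rays}, the contribution of $B_w$ to its integral comes from a bounded neighborhood of $q_w$, and $B_v$ contributes nothing. In the chart at $q_w$ we have $\varphi(0)=\eta^{-j}e_w$. Comparison with the model shows that the integral is
\[c_0I^{-1}\sum_w\chi_w\langle Q_we_w,e_w\rangle+o(1)\]
for a constant $c_0>0$. Its limit is a positive combination of the pairings of $\Theta$ with the rotation averages of the limiting operators. This vanishes for operators of mean zero. The same computation with $Q_w=1$ gives a positive limit.
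\end{proof}

\subsection{Proof of Proposition \ref{p:tail}}
Insert \eqref{e:gain} in \eqref{e:budget}, and apply Lemma \ref{l:equi} to the $Z_w$. When $\psi'=0$ we obtain
\[(1-\delta)\sum_w\chi_w\|c_w\|^2\le\|\psi\|^2+o(1)(I+\cE),\qquad I\le C\Big(\cE+\sum_w\chi_w\|c_w\|^2\Big).\]
Hence $I\le C\cE$. When $\psi'\ne0$ the same argument gives $I\le C\cE/\eta$. Neither bound depends on $\tau$. Since $|\beta|\le CF_0$, letting $\tau\to\infty$ shows that $\beta$ is in $L^2(Y)$. By Lemma \ref{l:lag}, \emph{for any sources, the vector of classes of $\beta$ lies in $\cL$.}

Now take $\psi=a$ and $\psi'=0$, so that $\cE=\|a\|^2$, and put $\hat a=(c_w)_{w\neq v}$. Then $\|\hat a\|^2\le(1+o(1))\|a\|^2/(1-\delta)$. For $S\in\fp$ the operators $S_w$ have mean zero, so Lemma \ref{l:equi} gives $|\langle S\hat a,\hat a\rangle|\le o(1)\|S\|\,\|a\|^2$. Since $\delta$ was arbitrary, the proposition follows.\qed

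\subsection{Proof of Proposition \ref{p:cross}}
Choose coordinates at $v$ so that $[v,w]$ leaves $B_v$ at the point $z_0$ over $0$. Rays leaving near $z_0$ reach $B_w$ in bounded time, so they are not deep anywhere before that. The map sending their coordinate in $T_v$ to $x_\inn$ at $w$ is a M\"obius map which exchanges $0$ and $\infty$. It takes linear subspaces to linear subspaces.

Let $\gamma_1,\gamma_2\subset T_v$ be complementary coordinate $j$--tori, which meet only at $0$. Choose $j$--tori $\gamma_1',\gamma_2'\subset T_w$ which meet only at $0$ and agree on $\{|x|\le1\}$ with the corresponding linear subspaces. They can be obtained from coordinate tori by a diffeomorphism, and chosen from a compact family independent of $L$.

Use the M\"obius map to form the connected sum $T_v\mathbin{\#}T_w$ along the sphere $|x_\inn|=\rho$. In it, $\gamma_1\mathbin{\#}\gamma_1'$ and $\gamma_2\mathbin{\#}\gamma_2'$ are disjoint. Choose Thom forms for them with very thin supports. For $i=1,2$, let $\psi$ be the $i$th Thom form on the $T_v$ side and slightly past the sphere, extended to a closed form over the missing disk. This is possible because $H^j(S^{n-1})=0$. Choose $\psi'$ at $w_0=w$ so that $\varphi_\out$ is the $i$th Thom form on the $T_w$ side. Let $\beta^i$ be the resulting field and $a^i\in\cL$ its vector of classes. Then $\int_{T_v}a^1_v\wedge a^2_v=\pm1$.

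By transversality and Lemma \ref{l:rays}, there are $s,c_1>0$ independent of $L$ with the following properties.
\begin{enumerate}
\item[(i)] On $\partial B_v$, outside the $s$--ball about $z_0$, the supports of $\beta^1$ and $\beta^2$ are at least $c_1$ apart.
\item[(ii)] Rays which leave $B_v$ within $3s$ of $z_0$ reach depth at least $1$ in $B_w$. Among the points where these rays leave $B_w$, the supports of $\beta^1$ and $\beta^2$ are at least $c_1$ apart.
\end{enumerate}

Say that a ray \emph{visits} $u$ if it reaches depth $\ell/2$ in $B_u$. By Lemma \ref{l:rays}(1) and convexity of the metric, two rays visiting $u$ stay $o(1)$--close until they enter $B_u$. Consequently, if some ray is deep at $u'$ and later deep at $u$, then every ray visiting $u$ also visits $u'$.

Suppose that $a^1_u$ and $a^2_u$ are both nonzero for some $u\notin\{v,w\}$. Rule \eqref{e:rule} produces a nonzero form only from a nonzero form. So we can trace $\beta^i$ backwards from $u$ through successive deep passages. We arrive at a point $u_i\notin\{v,w\}$ and a ray $\varrho_i$, deep at $u_i$, which carries a nonzero value of $\beta^i$ unchanged from $B_v$ or from its exit from $B_w$. By the last paragraph $[v,u]$ visits $u_i$. Hence $\varrho_i$ is $o(1)$--close to $[v,u]$ until it enters $B_{u_i}$.

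If $[v,u]$ leaves $B_v$ at distance at least $2s$ from $z_0$, then neither $\varrho_i$ is deep at $w$, and (i) is contradicted. Otherwise both $\varrho_i$ cross $B_w$ before their deep passages at $u_i$. They leave $B_w$ at $o(1)$--close points, which contradicts (ii).\qed

\section{The invariant graph and proof of Theorem \ref{t:main}}\label{s:rigid}

\subsection{Balanced inner products}
The blocks in Proposition \ref{p:qi} need not be orthogonal. We compensate by changing the inner products.

\begin{lemma}\label{l:balance}
For large $L$ there is a $G$--invariant family of inner products on the $\cH_v$ for which the orthogonal projection $\Pi$ onto $\cL$ has all diagonal blocks $\Pi_{vv}$ equal to $\frac12$.
\end{lemma}
\begin{proof}
For $S\in\fp$, the operator $e^S$ preserves $\omega$. Let $\Pi_S$ be the projection onto $e^S\cL$ for the original inner product. By Lemma \ref{l:lag},
\[\Pi_S+*\,\Pi_S\,*^{-1}=1.\]
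So $\Xi(S)=((\Pi_S)_{vv}-\frac12)_v$ defines a continuous map $\Xi\colon\fp\to\fp$. If $\Xi(S)=0$, then the inner product $\langle e^S\cdot,e^S\cdot\rangle$ works.

Let $a\in\cH_v$ be a unit vector, and apply Proposition \ref{p:tail}. Pairing $a$ with $a+\hat a\in\cL$ gives $\|\Pi_0a\|^2\ge1/(2+\delta)$. The same holds for $*^{-1}a$, so $\|\Pi_0a\|^2=\frac12+O(\delta)$. Therefore
\[\big\|\Pi_0a-\tfrac12(a+\hat a)\big\|^2=\|\Pi_0a\|^2-1+\tfrac14\|a+\hat a\|^2=O(\delta).\]
The derivative of $\Pi_{tS}$ is $(1-\Pi_{tS})S\Pi_{tS}+\Pi_{tS}S(1-\Pi_{tS})$, so its second derivative is $O(\|S\|^2)$. If $Sa=sa$, then Proposition \ref{p:tail} gives
\[\frac{d}{dt}\Big|_{t=0}\langle\Pi_{tS}a,a\rangle=2s\|\Pi_0a\|^2-2\langle S\Pi_0a,\Pi_0a\rangle=\frac s2+O(\sqrt\delta\,\|S\|).\]
Give $\fp$ the Hilbert--Schmidt inner product, summed over $V/G$. Summing over an eigenbasis of $S$, we get for $|S|\le1$
\[\langle\Xi(S),S\rangle\ge\tfrac12|S|^2-C\big(\sqrt\delta\,|S|+|S|^3\big),\]
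where $C$ depends only on $M$. For small $\delta$ this is positive on some sphere about $0$. By Brouwer's theorem $\Xi$ has a zero.
\end{proof}

We use these inner products from now on. Define
\[k(v,w)=\operatorname{tr}(\Pi_{vw}\Pi_{wv}),\]
the squared Hilbert--Schmidt norm of the block $\Pi_{vw}$.

\begin{proposition}\label{p:kernel}
In Proposition \ref{p:qi} we have $k'(\sigma v,\sigma w)=k(v,w)$ for all $v,w$.
\end{proposition}
\begin{proof}
It is enough to prove $\mathsf A\Pi'=\Pi\mathsf A$. The blocks of $\mathsf A$ have only finitely many singular values. Let $s$ be the largest, and let $E'\subseteq\cH'$ be the sum of the corresponding singular subspaces. Take $a\in E'$ supported at one point. Then $\mathsf Aa$ is also supported at one point, so Lemma \ref{l:balance} gives
\[\frac{s\|a\|}{\sqrt2}=d(\mathsf Aa,\cL)\le\|\mathsf A(a-\Pi'a)\|\le s\|a-\Pi'a\|=\frac{s\|a\|}{\sqrt2}.\]
Equality in the first inequality means $\mathsf A\Pi'a=\Pi\mathsf Aa$. Equality in the second means $a-\Pi'a\in E'$.

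Thus $\Pi'$ preserves $E'$, the operator $\Pi$ preserves $\mathsf AE'$, and $\mathsf A$ intertwines them there. The orthogonal complements of $E'$ and $\mathsf AE'$ are then invariant too, and $\mathsf A$ maps one onto the other. Repeat the argument on these complements. It ends after finitely many steps.
\end{proof}

\begin{proposition}\label{p:graph}
For $\epsilon>0$, let $\cG$ be the graph on $V$ which joins distinct $v,w$ when $k(v,w)\ge\epsilon$. It is locally finite, and for small $\epsilon$ it is connected. In that case the identity of $V$ is a quasi-isometry between $\cG$ and $X$.
\end{proposition}
\begin{proof}
Local finiteness holds because $\sum_wk(v,w)=\operatorname{tr}\Pi_{vv}$ is finite. Let $V_0$ be a class of the equivalence relation generated by $k>0$. Restriction to $V_0$ commutes with $\Pi$, so it preserves $\cL$. If $V_0\ne V$, there are adjacent points $v\in V_0$ and $w\notin V_0$. With $a^1,a^2$ as in Proposition \ref{p:cross}, Lemma \ref{l:lag} gives
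\[0=\omega(a^1|_{V_0},a^2)=\int_{T_v}a^1_v\wedge a^2_v\ne0.\]
So $V_0=V$. There are finitely many orbits of adjacent pairs, so one $\epsilon$ connects them all. The last claim follows because $G$ acts properly and cocompactly on both spaces.
\end{proof}

\subsection{Discreteness}
By Propositions \ref{p:qi}, \ref{p:kernel} and \ref{p:graph}, the map $\operatorname{Aut}(\cG)\to\QI(G)$ is onto. The stabilizer $U$ of a vertex in $\operatorname{Aut}(\cG)$ is profinite. It acts continuously on $\partial X$ by uniformly quasisymmetric maps.

\begin{proposition}\label{p:discrete}
The image of $U$ in $\operatorname{Homeo}(\partial X)$ is finite.
\end{proposition}
\begin{proof}
Let $d$ be the metric of Lemma \ref{l:dim}. Averaging over Haar measure gives a $U$--invariant metric with the same topology,
\[d_U(\xi,\xi')=\Big(\int_Ud(g\xi,g\xi')^Q\,dg\Big)^{1/Q}.\]
Cover $\partial X$ by small $d$--balls $O_i$ such that the concentric balls $\frac15O_i$ are disjoint. By quasisymmetry and Ahlfors regularity, $\operatorname{diam}(gO_i)^Q$ is at most a constant times the measure of $g(\frac15O_i)$. So $\sum_i\operatorname{diam}(gO_i)^Q$ is bounded independently of $g$ and of the cover. Integrating over $U$ shows that $d_U$ has finite $Q$--dimensional Hausdorff measure. Its $(n+1)$--dimensional measure is therefore zero, and $\dim\partial X\le n$.

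Choose a map $h\colon\partial X\to S^n$ which represents a generator of $\check H^n(\partial X)$. Average it in $\R^{n+1}$ over a small open subgroup $U'\le U$, and normalize. We may thus assume that $h$ is $U'$--invariant. We claim that $U'$ acts trivially on $\partial X$.

Suppose not. Then some Sylow pro-$p$ subgroup $U_p\le U'$ has a proper fixed set $W\subset\partial X$. If $w\in V$ is close to a point of $\partial X\setminus W$, then $\pi_w(W)$ lies in a small disk. By Lemma \ref{l:ring}(1), the generator of $\check H^n(\partial X)$ vanishes on $W$. So $h|_W$ is null-homotopic, by Hopf's theorem. Apply homotopy extension on $\partial X/U_p$, and then approximate by a Lipschitz map. We may now assume that $h$ is $U_p$--invariant, that it is $d_U$--Lipschitz, and that $h(W)$ lies in a small disk.

By Eilenberg's inequality, almost every fiber of $h$ has zero one-dimensional Hausdorff measure. Choose such a fiber $h^{-1}(z)$ disjoint from $W$. It is compact and totally disconnected, and $U_p$ acts on it without a global fixed point. It therefore has a finite $U_p$--invariant partition into clopen sets $W_i$, none of which is invariant.

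Pull back the generator of $H^n(S^n,S^n\setminus\{z\})$. The result is an invariant class in cohomology with supports in $h^{-1}(z)$, and so it is a sum of classes with supports in the $W_i$. Let $d_i\in\Z=\check H^n(\partial X)$ be their images. Then $\sum d_i=1$. The group $U_p$ acts trivially on $\check H^n(\partial X)$, so $d_i$ is constant on each orbit of the $W_i$. Every such orbit has size divisible by $p$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The group $\QI(G)$ acts faithfully on $\partial X$. So the image of $U$ in $\QI(G)$ is finite. Since $V/G$ is finite, $\operatorname{Aut}(\cG)$ is a finite union of sets $GgU$. Hence the image of $G$ has finite index.

If $g\in G$ acts trivially on $\partial X$, then it fixes every $v\in V$ by Lemma \ref{l:ring}(1). It then fixes the geodesics between these points, which meet $Y$. Since $G$ acts freely on $Y$, we get $g=1$.
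\end{proof}

\section{Partial cones and proof of Theorem \ref{t:mixed}}\label{s:partial}

Cusp groups are separable, so after passing to a finite cover we may assume that $M$ has at least $n$ cusps. Let $p$ be a large prime. We show that the cover $M_p$ of Remark \ref{r:congruence} has the required property.

Put $N_1=pP_1$. For $i\ge2$, let $N_i$ be a direct summand of $pP_i$ whose shortest nonzero vector has length at least $p^2$. Choose the ranks of these summands to form the set $A\setminus\{n\}$. Let $G$ be the corresponding quotient of $\Gamma$. The image $G^\circ$ of $\Gamma_p$ in $G$ is the fundamental group of a $2\pi$--filling of $M_p$, and belongs to $\cM_A$.

Let $X$ be the universal cover of this filling. Over the first cusp we use the metric of Section \ref{s:prelim}, with $L$ the systole of $\R^n/N_1$. Let $V$ be the set of these cone points. In each remaining cusp $B_u$, scale the coordinates so that the filled lattice has shortest vector of length $s_0$. Then $B_u=\{y\ge\eta_u\}$ with $\eta_u\le C\eta^2$. Use the metric of \cite[Theorem 2.7]{FM} in $D_u=\{y\ge1\}$. The space $X$ is CAT$(0)$, and each $B_u$ is a convex neighborhood of a line or flat. Let $Y$ be the complement of the interiors of all the cusps.

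\begin{lemma}
For large $p$, Propositions \ref{p:qi}, \ref{p:kernel} and \ref{p:graph} hold for these spaces.
\end{lemma}
\begin{proof}
There are three changes to make.

First, we replace $\check H^*(\partial X)$ by the direct limit of the cohomology of complements of balls. This ring is a quasi-isometry invariant. By \cite[Section 5.1]{FM}, a generic metric sphere is, up to homotopy, a connected sum with one summand for each singular component inside it, and projections between spheres pinch summands. A point of $V$ contributes its torus. The other components contribute joins of spheres with tori, which are simply connected. So the degree one part is still $\bigoplus_vH^1(T_v)$. Below degree $n$, the conclusions of Lemma \ref{l:ring} hold for the subring which it generates. Only this subring was used in Proposition \ref{p:qi}.

Second, $B_u$ and $\partial B_u$ are products of a Euclidean space of positive dimension with a compact space, up to equivariant homotopy on a finite index subgroup of their stabilizer. They have no reduced $\ell^2$--cohomology. So we still have $\bar H^j_{(2)}(\partial Y)=\cH$, and $\bar H^{j+1}_{(2)}(Y,\partial Y)$ injects into $\bar H^{j+1}_{(2)}(X)$. Lemma \ref{l:lag} follows as before.

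Third, Section \ref{s:cocycles} used only the CAT$(0)$ inequality and the geometry of the hyperbolic part. Lemma \ref{l:rays}(1), (2) and the first assertion of (3) hold for $B_u$, with $\eta_u$ in place of $\eta$. At $u$ we replace \eqref{e:rule} by
\[\varphi_\out=J^*d(\vartheta\,\mathsf p\varphi_\inn),\]
extended by zero for $|x|\ge2\rho$. Define $m_u$ using the factor $\eta_u^n$. Then $\|\varphi_\out\|_*\le Cm_u$, and
\[\sum_u\chi_um_u^2\le C\max_u(\eta_u/\eta)^nI=o(1)I .\]
So these cusps contribute only to the error terms. In Lemma \ref{l:equi} we take the test function at the first cusp alone. Adjacency is defined using only the horoballs over that cusp. The proofs of Propositions \ref{p:tail} and \ref{p:cross}, of Lemma \ref{l:balance}, and of Propositions \ref{p:kernel} and \ref{p:graph} are otherwise unchanged.
\end{proof}

Now fix $p$, and take a sequence of such fillings in which the shortest vectors of the $N_i$, for $i\ge2$, tend to infinity. Suppose that the groups $G^\circ$ lie in finitely many quasi-isometry classes. Pass to a subsequence lying in one class.

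By Propositions \ref{p:kernel} and \ref{p:graph}, all these torsion-free groups act freely on one connected, locally finite graph $\cG$, with the same number of vertex orbits. Since they are finitely presented, filling in the cycles of $\cG$ up to some fixed length makes it simply connected. The groups are therefore fundamental groups of $2$--complexes of bounded size. After passing to a further subsequence, they are all isomorphic to one group $G^\circ$.

Let $G_\infty$ be the image of $\Gamma_p$ in the quotient of $\Gamma$ obtained by killing $N_1$ alone. Our fillings give noninjective surjections $G_\infty\to G^\circ$. Each nontrivial element survives under all but finitely many of them \cite{GM1,Os}. The target is torsion-free and hyperbolic relative to abelian subgroups. As in the proof of \cite[Proposition 2.12]{FM}, a theorem of Groves \cite{Gr} now shows that $G_\infty$ is abelian or splits over an abelian subgroup.

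On the other hand, Groves and Manning \cite{GM2} prove that a connected Bowditch boundary without local cut points retains these properties under long fillings, when the peripheral groups are polycyclic. They also show that such a boundary rules out splittings over elementary subgroups. The Bowditch boundary of $\Gamma$ is $S^n$, and $G_\infty$ has finite index in a long filling of $\Gamma$. So $G_\infty$ is nonelementary and has no abelian splitting. This contradiction proves Theorem \ref{t:mixed}.\qed

\section{Further questions}\label{s:questions}

We needed $n$ to be even so that the conformally invariant norm on $j$--forms is a Hilbert norm. In general it is an $L^{n/j}$ norm, and we have no analogue of Proposition \ref{p:kernel}.

\begin{question}
Does Theorem \ref{t:main} hold when $M$ has even dimension at least $4$? Can the bound $b$ on the shape be dropped?
\end{question}

Lines and flats have infinite amenable stabilizers, so they contribute nothing to $\cH$. This is why we need a cusp collapsed to a point.

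\begin{question}
Suppose $n\ge3$ and $n\notin A$. Are long fillings in $\cM_A$ quasi-isometrically rigid? In particular, is this true for the manifold fillings, where $A=\{1\}$?
\end{question}

\end{document}
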